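\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\tD}{\widetilde D}
\newcommand{\tb}{\tilde b}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title[Finn's starting problem in two dimensions]{Finn's Starting Problem for the Navier--Stokes Equations in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

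\begin{abstract}
In 1965, Robert Finn asked whether the flow around a body that is accelerated from rest to a small constant velocity converges to the corresponding steady flow. In three dimensions this was proved in 1997. We prove it in two dimensions. More generally, below a Reynolds number that depends only on the body, the steady flow of Finn and Smith attracts all flows of finite energy, and all of its own finite-energy perturbations, whatever their size. The convergence is uniform, and it holds in the Dirichlet norm at the optimal rate $t^{-1/4}$.
\end{abstract}

\maketitle

\section{Introduction}

Brandolese, Pageard and Perusato \cite{BPP} recently developed a way to compare a planar Navier--Stokes flow with a simpler flow when the data are arbitrary in $L^2$, so that no decay rate of the energy is available. We use their argument to determine the large-time behavior of the flow past a moving body.

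Let $\cO\subset\R^2$ be the closure of a smooth, bounded, simply connected domain, and let $\Omega=\R^2\setminus\cO$. We may assume that $0$ is interior to $\cO$ and that $\cO$ lies in the unit disc. If the body $\cO$ translates with velocity $-a(t)$, the equations in a frame attached to it are
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_tu+(a+u)\cdot\nabla u=\Delta u-\nabla p,\qquad \dv u=0 &&\text{in }\Omega,\\
&u=-a(t)&&\text{on }\partial\Omega,\\
&u(\cdot,0)=u_0,
\end{aligned}\right.
\end{equation}
and the fluid is at rest at infinity. We always extend $u$ by $-a(t)$ inside $\cO$. When $a\equiv\lambda e_1$, the parameter $\lambda>0$ is the Reynolds number.

The \emph{starting problem}, posed by Finn \cite{Finn}, is the following. Suppose that $u_0=0$, $a(0)=0$, and $a(t)=\lambda e_1$ after a finite time, with $\lambda$ small. Does $u(t)$ converge to a stationary solution? In three dimensions, Heywood \cite{Hey} obtained a partial answer, and Galdi, Heywood and Shibata \cite{GHS} solved the problem. Hishida and Maremonti \cite{HM} extended their result to weak solutions with large data, and Takahashi \cite{Tak} treated higher dimensions. These last three works rely on $L^q$--$L^r$ estimates for the Oseen semigroup.

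In two dimensions, the expected limit is given by the following classical theorem. Set $\Xi(\xi)=\log(2/\xi)$ for $0<\xi\le1$, and $\Xi(\xi)=\xi^{-1/2}$ for $\xi>1$.

\begin{Theorem}[R.\,Finn and D.\,R.\,Smith, 1967 \cite{FS}; D.\,R.\,Smith, 1965 \cite{Smi}]\label{th:FS}
For all sufficiently small $\lambda>0$, system \eqref{NS} with $a\equiv\lambda e_1$ has a stationary solution $U$, smooth in $\overline\Omega$, such that
\begin{equation}\label{FS1}
|U(x)|\le \frac{M\lambda}{|\log\lambda|}\,\Xi(\lambda|x|),
\end{equation}
where $M$ depends only on $\cO$. For every $\kappa>0$ there are $C,c>0$, depending on $\lambda$, such that
\begin{equation}\label{FS2}
|U(x)|+|x|^{1/2}|\nabla U(x)|\le C\big(|x|^{-1/2}e^{-c(|x|-x_1)}+|x|^{-1+\kappa}\big)\qquad\text{in }\Omega.
\end{equation}
Moreover, for a positive multiple $F$ of the drag, which is nonzero,
\begin{equation}\label{FS3}
U_1(x)=-Fx_1^{-1/2}e^{-\lambda x_2^2/(4x_1)}+o(x_1^{-1/2})\qquad\text{as }x_1\to+\infty,\quad \lambda x_2^2\le x_1.
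\end{equation}
\end{Theorem}

See also \cite{KR} for \eqref{FS1}, and \cite[Chapter XII]{Gal} for \eqref{FS2}--\eqref{FS3}. Korobkov and Ren \cite{KR} proved that, for small $\lambda$, $U$ is the only stationary solution with finite Dirichlet integral.

Much less is known about the dynamics near $U$. The estimates for the planar Oseen semigroup obtained by Hishida \cite{His} degenerate as $\lambda\to0$. The closest earlier result is due to Maekawa \cite{Mae}, who proved that $U$ is asymptotically stable under \emph{small and well-localized} perturbations. This does not cover the starting problem, where the initial perturbation is $-U$ and has infinite energy by \eqref{FS3}. The usual energy method also fails, because in the wake $U$ decays only like $|x|^{-1/2}$, too slowly for Hardy's inequality. To our knowledge, both the planar starting problem and the stability of $U$ under large perturbations have remained open.

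\subsection*{Statement of the main result.}
Let $a\equiv\lambda e_1$. We consider initial data that are divergence-free in $\R^2$ and satisfy
\begin{equation}\label{data}
u_0=-\lambda e_1\ \text{ on }\cO,\qquad u_0-\alpha U\in L^2(\R^2),\qquad\alpha\in\{0,1\}.
\end{equation}
The case $\alpha=0$ consists of the flows of finite energy, and the case $\alpha=1$ of the finite-energy perturbations of $U$. By the classical two-dimensional theory \cite{Lad}, \eqref{NS} has a unique solution with
\[
u-\alpha U\in C([0,\infty),L^2)\cap L^2_{\rm loc}([0,\infty),H^1).
\]
For $t>0$ it is smooth, with $\nabla^2u\in L^2(\Omega)$ and $\partial_tu\in H^1_0(\Omega)$.

\begin{Theorem}\label{th:main}
Let $1/4<\mu<1/2$. There exists $\lambda_0>0$, depending only on $\cO$ and $\mu$, such that for $0<\lambda<\lambda_0$ and every $u_0$ satisfying \eqref{data}, the following holds as $t\to+\infty$.
\begin{enumerate}
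\item[i)] For every $R>0$,
\[
\|u(t)-U\|_{L^2(B_R)}=O(t^{-\mu}).
\]
\item[ii)] For every $\delta>0$,
\[
\|\nabla(u(t)-U)\|_{L^2(\Omega)}=O(t^{-1/4})\qquad\text{and}\qquad\|u(t)-U\|_{L^\infty(\Omega)}=O(t^{-1/4+\delta}).
\]
\end{enumerate}
\end{Theorem}

Fixing $\mu=1/3$ gives a threshold $\lambda_0$ that depends only on the body. If $a$ is any Lipschitz function and $u_0$ has finite energy, then $u(t)$ has finite energy for all $t$. We can therefore apply the theorem from the time at which $a$ becomes constant, and this answers Finn's question.

\begin{Corollary}\label{cor}
Let $0<\lambda<\lambda_0$, and let $a\colon[0,\infty)\to\R^2$ be Lipschitz, with $a(t)=\lambda e_1$ for all large $t$. Then every finite-energy solution of \eqref{NS}, in particular the one starting from rest, converges to $U$ as in Theorem~\ref{th:main}.
\end{Corollary}

\begin{Remark}
Neither the initial datum nor the transient motion of the body has to be small. Example~\ref{Ex} shows that $\|\nabla(u(t)-U)\|_{L^2}\approx t^{-1/4}$ for \emph{every} finite-energy solution. We do not claim that the rates in $L^\infty$ and in $L^2(B_R)$ are optimal.
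\end{Remark}

\begin{Remark}[The method]
We take two arguments from \cite{BPP}. The first is the time-weighted vorticity estimate of \cite[Lemmas 2.1 and 2.3]{BPP}. It gives a decay rate for the gradient of a free flow even when the energy has none. The second is the bootstrap in the proof of \cite[Theorem 1.3]{BPP}: split the memory term at $t/2$, divide by a profile $\Phi$ that dominates its own Ces\`aro mean, and absorb the running supremum.

The new step is Lemma~\ref{lem:energy}, which produces a memory term of this kind in the presence of the wake. It is an energy inequality whose weight follows the fluid that will reach the body at a given time $T$. At time $0$ this fluid is far upstream, so large data are small in the weighted norm.

Energy estimates with polynomial weights in the whole space appear in \cite{FL}. Our treatment of the pressure created by the body is related to Wolf's idea \cite{Wolf} of absorbing a harmonic pressure into the velocity. The logarithmic cutoff \eqref{lift} is a standard device for small obstacles.
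\end{Remark}

\paragraph{\bf Notation}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\R^2)$, and $\|\cdot\|_q$ for the $L^q$-norm. The Leray projector onto $L^2_\sigma(\R^2)$ is $\P$. We set $B_R=B(0,R)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $(\dv A)_j=\sum_i\partial_iA_{ij}$.

The constants denoted by $C$, and those implicit in $\lesssim$ and $\approx$ in Section~2, depend only on $\cO$ and $\mu$. Constants that may also depend on $\lambda$ and $u_0$ are denoted by $C_*$.

\section{Proof of the main theorem}

We replace $u$ by $\lambda^{-1}u(x/\lambda,t/\lambda^2)$, do the same for $U$, and keep the notation $u,U,\Omega$. Then $a=e_1$, and the body is $\lambda\cO\subset B_{1/2}$. Let $\epsilon=1/|\log\lambda|$. Theorem~\ref{th:FS} gives, on $\R^2$ and for $R\ge1$,
\begin{gather}
|U(x)|\lesssim\epsilon\,\Xi(|x|)\lesssim\epsilon|x|^{-1/2},\label{U1}\\
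|U|^2+|\nabla U|\le\frac{C_*}{1+|x|},\qquad\int_{B_R}|U|^2\le C_*R^{1/2},\qquad\int_{|x|>R}\big(|\nabla U|^2+|U|^4\big)\le C_*R^{-1/2}.\label{U2}
\end{gather}

Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$, and set
\begin{equation}\label{lift}
\ee=-\nabla^\perp\Big(x_2\,\vartheta\Big(\frac{\log|x|}{\log\lambda}\Big)\Big).
\end{equation}
This field equals $e_1$ on the body and vanishes for $|x|\ge\lambda^{1/3}$. It satisfies $|\ee|\lesssim1$ and $\|\ee\|_{H^1}^2\lesssim\epsilon$.

Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. If $y$ is divergence-free in $B_1$, write $y=\nabla^\perp\psi$ with $\int_{B_1}\psi=0$, and put
\[
\cC y=\nabla^\perp(\chi\psi).
\]
Then $\cC y$ is divergence-free, supported in $B_1$, and equal to $y$ on $B_{1/2}$. The operator $\cC$ does not depend on $\lambda$, and it is bounded in the norms of $L^2$, $H^1$, $L^\infty$ and $W^{1,\infty}$ on $B_1$.

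Given $c\in\R^2$ and $r\ge6$, we set
\[
\rho(x)=\sqrt{r^2+|x-c|^2},\qquad\phi=\Big(\frac r\rho\Big)^3,\qquad\|y\|_\phi^2=\int\phi|y|^2,
\]
and
\[
\rho_0=\rho(0),\qquad\phi_0=\phi(0),\qquad L=\log(e+\rho_0).
\]
Note that $\int\phi\approx r^2$. On $B_{\rho_0/2}$ we have $\rho\approx\rho_0$ and $\phi\approx\phi_0$, and outside this disc $\rho\le3|x|$. We let $A_j=\{2^jr\le\rho<2^{j+1}r\}$ for $j\ge0$.

Our first lemma will control the pressure.

\begin{Lemma}\label{lem:H}
Let $\varphi$ be smooth and constant on $B_2$, with $|\varphi|+\rho|\nabla\varphi|\lesssim\phi$. For a divergence-free field $y$ with $\|y\|_\phi<\infty$, let
\[
Hy=(I-\P)(\varphi y)=\nabla\Delta^{-1}(y\cdot\nabla\varphi).
\]
Then $Hy$ is harmonic and divergence-free in $B_2$, and
\begin{equation}\label{H1}
\|Hy\|_{W^{1,\infty}(B_1)}\lesssim\sqrt L\,r\rho_0^{-2}\|y\|_\phi.
\end{equation}
Moreover, $\nabla Hy=M_1+M_2$, where
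\begin{equation}\label{H2}
\int\rho^2\phi^{-1}|M_1|^2\lesssim\|y\|_\phi^2,\qquad|M_2|\lesssim r^{-2}\phi\,\|y\|_\phi.
\end{equation}
\end{Lemma}

\begin{proof}
The function $g=y\cdot\nabla\varphi=\dv(\varphi y)$ vanishes on $B_2$, has zero integral, and satisfies $|g|\lesssim\phi|y|/\rho$. For $|x|\le3/2$ and $|z|\ge2$ we have
\[
\Big|\frac{x-z}{|x-z|^2}+\frac c{\rho_0^2}\Big|\lesssim\frac{\rho(z)}{\rho_0|z|}.
\]
Indeed, if $\rho(z)\ge\rho_0/4$, we bound the two terms separately and use $|z|\le5\rho(z)$. Otherwise $|z|\approx|c|\approx\rho_0$, and the mean value theorem applies. Since $\int g=0$, we obtain for $|x|\le3/2$
\[
|Hy(x)|\lesssim\frac{\|y\|_\phi}{\rho_0}\Big(\int_{|z|\ge2}\frac{\phi}{|z|^2}\dd z\Big)^{1/2}\lesssim\frac{\|y\|_\phi}{\rho_0}\Big(\phi_0L+\frac{r^2}{\rho_0^2}\Big)^{1/2}.
\]
This gives \eqref{H1}, by the interior estimates for harmonic functions.

On $A_i$, let $M_1=\sum_{j\ge i-2}\nabla^2\Delta^{-1}(g1_{A_j})$. The sequence $a_j=2^{5j/2}r\|g\|_{L^2(A_j)}$ has $\ell^2$-norm at most $C\|y\|_\phi$, and
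\[
2^{5i/2}r\|M_1\|_{L^2(A_i)}\le\sum_{j\ge i-2}2^{5(i-j)/2}a_j.
\]
This proves the bound on $M_1$.

On $A_i$, the remainder $M_2$ is the integral of $g(z)$ over $\{\rho(z)<2^{i-2}r\}$ against the kernel of $\nabla^2\Delta^{-1}$. Replacing $z$ by $c$ in the kernel costs $C\rho(x)^{-3}\int\rho|g|$. Since $\int g=0$, the integral of $g$ over this set is at most $C\rho(x)^{-1}\int\rho|g|$ in absolute value. Hence $|M_2|\lesssim\rho^{-3}\int\rho|g|\lesssim\rho^{-3}r\|y\|_\phi$.
\end{proof}

Let $V$ be the space of divergence-free fields in $H^1(\R^2)$ that vanish on the body. We consider weak solutions of
\begin{equation}\label{veq}
\partial_tv+\partial_1v+v\cdot\nabla v-\Delta v+\nabla p=\dv G\quad\text{in }\Omega\times(0,T),
\end{equation}
where $G\in L^2(\R^2\times(0,T))$. We assume that $v$ is the sum of a constant multiple of $U+\ee$ and an element of $L^2(0,T;V)\cap H^1(0,T;V')$. Thus, for $\Psi\in V$,
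\begin{equation}\label{weak}
\langle\partial_tv,\Psi\rangle=-\langle\partial_1v,\Psi\rangle-\langle\nabla v-v\otimes v+G,\nabla\Psi\rangle.
\end{equation}
We now let $c$ and $r$ depend smoothly on $t$, with $c'=e_1$ and $-1\le r'\le0$, and we put
\[
\cE=\|v\|_\phi^2,\qquad D=\|\nabla v\|_\phi^2,\qquad\cG=\|G\|_\phi^2,\qquad\Lambda=\sup_{R\ge r}\frac1{R^2}\int_{B(c,R)}|v|^2.
\]

\begin{Lemma}\label{lem:energy}
There exists $\eta_0>0$, independent of $\lambda$, with the following property. Suppose that $0<\eta\le\eta_0$ and that, on some time interval,
\begin{equation}\label{hyp}
\rho_0\Lambda\le\eta\qquad\text{and}\qquad\rho_0L^3\le\eta r^2.
\end{equation}
Then on this interval there is an absolutely continuous function $Q$ such that $\cE/2\le Q\le2\cE$ and
\begin{equation}\label{key}
Q'+D\le C\eta\,\frac{\cE}{\rho_0}+C\cG.
\end{equation}
\end{Lemma}

\begin{proof}
Since $r\le\rho_0$, condition \eqref{hyp} gives $L/r\le\eta$, so $r$ is large. Let $\tD=D+\cE/r^2$ and $\ell=\|v\|_{L^2(B_3)}$. Ladyzhenskaya's inequality, applied to $v$ on each $A_j$ and to $\phi^{1/2}v$ on $\R^2$, gives the first two of the bounds
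\begin{equation}\label{el1}
\int\phi\rho^{-2}|v|^4\lesssim\Lambda\tD,\qquad\int\phi^2|v|^4\lesssim\cE\tD,\qquad\cE\lesssim r^2\Lambda.
\end{equation}
The third follows by summing over the sets $A_j$. Comparing the averages of $v$ on dyadic discs between $B_3$ and $B_{\rho_0/2}$, we get the first of the bounds
\begin{equation}\label{el2}
\phi_0\ell^2\lesssim L\tD,\qquad\phi_0\ell^2\lesssim\cE,\qquad\ell\lesssim\rho_0\sqrt\Lambda.
\end{equation}
The other two are immediate.

\smallskip\noindent\emph{The test function.}
Fix $\chi_1\in C_c^\infty(B_3)$ with $\chi_1=1$ on $B_2$, and set $\varphi=\phi+\chi_1(\phi_0-\phi)$. Then $\varphi=\phi_0$ on $B_2$ and $\varphi/\phi=1+O(1/r)$. Both $\varphi$ and $r\partial_t\varphi$ satisfy the assumptions of Lemma~\ref{lem:H}. Since $(\partial_t+\partial_1)\phi=r'\partial_r\phi\le0$, we have
\begin{equation}\label{transport}
(\partial_t+\partial_1)\varphi\le Cr^{-1}\phi_0\,1_{B_3}.
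\end{equation}

Define $Kv\in L^2_\sigma(\R^2)$ by $\langle Kv,y\rangle=\langle v,\cC y\rangle$ for all $y\in L^2_\sigma(\R^2)$. This functional only involves $y|_{B_1}$. Hence $Kv=\P k$, where $k$ is supported in $\overline{B_1}$ and $\|k\|\lesssim\ell$. It follows that
\begin{equation}\label{K}
|Kv|+|x||\nabla Kv|\lesssim\ell|x|^{-2}\quad(|x|\ge2),\qquad\|Kv\|_\phi^2\lesssim(\phi_0+r^2\rho_0^{-4})\ell^2\lesssim\cE.
\end{equation}
With $H$ the operator associated with $\varphi$, let
\[
h=H(v-Kv),\qquad\psi=(\varphi-\phi_0)Kv,\qquad\Psi=\varphi v-h+\cC h-\psi.
\]
Then $\Psi\in H^1(\R^2)$ is divergence-free. On $B_{1/2}$ it equals $\phi_0v$, so $\Psi\in V$.

If $y\in L^2_\sigma(\R^2)$, the field $\P((\varphi-\phi_0)y)=(\varphi-\phi_0)y-Hy$ equals $-Hy$ on $B_2$. Therefore $\langle Kv,(\varphi-\phi_0)y\rangle=-\langle v,\cC Hy\rangle$. Using this identity twice, we find
\[
\langle\Psi,y\rangle=\int\varphi\,v\cdot y+\langle\cC Hv,y\rangle+\langle v,\cC Hy\rangle+\int(\varphi-\phi_0)\,Kv\cdot Ky.
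\]
The right-hand side is a \emph{symmetric} bilinear form in $(v,y)$. We define $Q$ to be its value at $(v,v)$, namely
\[
Q=\int\varphi|v|^2+\langle v,\cC H(2v-Kv)\rangle.
\]
By \eqref{H1}, \eqref{el2} and \eqref{K}, the last term is at most $C\sqrt L\,\cE/r$ in absolute value. Thus $\cE/2\le Q\le2\cE$ if $\eta_0$ is small.

By symmetry and a mollification in time, $Q'$ equals $2\langle\partial_tv,\Psi\rangle$ plus the expression $Q$ with $\varphi$ replaced by $\partial_t\varphi$. Applying Lemma~\ref{lem:H} to $r\partial_t\varphi$, we get
\begin{equation}\label{Qprime}
Q'\le2\langle\partial_tv,\Psi\rangle+\int\partial_t\varphi\,|v|^2+C\sqrt L\,\cE/r^2.
\end{equation}
We insert \eqref{weak} and estimate the four parts of $\Psi$ separately.

\smallskip\noindent\emph{The part $\varphi v$.}
The transport term combines with the integral in \eqref{Qprime}, and \eqref{transport} applies. The cubic term equals $\int|v|^2v\cdot\nabla\varphi$. By \eqref{el1} and \eqref{el2}, the total is at most
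\[
-2\int\varphi|\nabla v|^2+C\,\frac Lr\,\tD+C\tD^{1/2}\Big(\frac{\sqrt\cE}r+\sqrt{\Lambda\cE}+\sqrt\cG\Big).
\]

\smallskip\noindent\emph{The part $h$.}
As $h$ is a gradient, the terms that are linear in $v$ vanish. By \eqref{H2}, \eqref{el1} and \eqref{K},
\[
\int(|v|^2+|G|)|\nabla h|\lesssim(\Lambda\cE\tD)^{1/2}+\frac{\cE^{3/2}}{r^2}+\frac{\sqrt{\cE\cG}}r\lesssim(\Lambda\cE\tD)^{1/2}+\frac{\sqrt{\cE\cG}}r.
\]

\smallskip\noindent\emph{The part $\cC h$.}
By \eqref{H1}, \eqref{el1} and \eqref{el2}, its contribution is at most a constant times
\[
\sqrt{L\cE}\,\frac r{\rho_0^2}\Big(\frac{\sqrt D+\sqrt\cG}{\sqrt{\phi_0}}+\ell^2\Big)\lesssim\frac{\sqrt{L\cE}}r\big(\sqrt D+\sqrt\cG\big)+\frac{L^{3/2}\rho_0\sqrt\Lambda}r\,\tD.
\]
By \eqref{hyp}, the last coefficient of $\tD$ is at most $\eta$.

\smallskip\noindent\emph{The part $\psi$.}
On $B_{\rho_0/2}$ we have $|\varphi-\phi_0|\lesssim\phi|x|/\rho_0$. Outside this disc, $\phi_0|x|^{-3}\lesssim\phi\rho_0^{-3}$. So \eqref{K} gives $|\nabla\psi|\lesssim\ell\phi\,\omega$, where
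\[
\omega=\frac{1_{\{2\le|x|\le\rho_0/2\}}}{\rho_0|x|^2}+\frac1{r\rho_0^2},\qquad\|\omega\|_\phi^2\lesssim\frac{\phi_0}{\rho_0^2}+\frac1{\rho_0^4}\lesssim\frac{\phi_0}{r^2}.
\]
We integrate the transport term by parts and use \eqref{el1} and \eqref{el2}. The contribution of $\psi$ is then at most a constant times
\[
\ell\int\phi\,\omega\big(|v|+|\nabla v|+|G|+|v|^2\big)\lesssim\frac{(L\tD)^{1/2}}r\big(\sqrt\cE+\sqrt D+\sqrt\cG\big)+(\Lambda\cE\tD)^{1/2}.
\]

Finally, $L/r\le\eta$ and $\Lambda+L/r^2\le2\eta/\rho_0$. Adding the four bounds and applying Young's inequality, we obtain \eqref{key} when $\eta_0$ is small.
\end{proof}

Next we compare $u$ with the flow that ignores the body. Let $b_0=u_0-\alpha U\in L^2_\sigma(\R^2)$, and let $b$ be the Leray solution of
\[
\partial_tb+\partial_1b+b\cdot\nabla b=\Delta b-\nabla\pi\quad\text{in }\R^2,\qquad b(0)=b_0.
\]
Up to a translation, $b$ is an ordinary Navier--Stokes flow.

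\begin{Lemma}\label{lem:free}
The function $m(t)=\|b(t)\|_\infty^2+\|\nabla b(t)\|^2$ is integrable on $(0,\infty)$, and $m(t)\le C_*/t$ for $t\ge1$. Consequently, for $0<p<1$ and $T\ge2$,
\begin{equation}\label{conv}
\int_0^Tm(t)(1+T-t)^{-p}\dd t\le\frac{C_*}{1-p}\,T^{-p}.
\end{equation}
\end{Lemma}

\begin{proof}
The bounds on $\|\nabla b\|$ follow from the energy equality and \cite[Lemma 2.1]{BPP}. The bound $\|b(t)\|_\infty=O(t^{-1/2})$ follows from Kato's theory \cite{Kato}, since $\|b(t)\|\to0$.

The embedding $L^2\subset\dot B^{-1}_{\infty,2}$ means that $\|e^{t\Delta}g\|_{L^2(\R^+,L^\infty)}\lesssim\|g\|$, see \cite[Theorem 2.34]{BCD}. On every compact interval $I\subset(0,\infty)$, Duhamel's formula therefore gives
\[
\|b\|_{L^2(I,L^\infty)}\lesssim\|b_0\|+\|b\|_{L^2(I,L^\infty)}\|\nabla b\|_{L^2(I,L^2)}.
\]
We cover $(0,\infty)$ by finitely many intervals on which the last factor is small, and obtain $m\in L^1$. To get \eqref{conv}, split the integral at $T/2$.
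\end{proof}

The field $\tb=b-\cC b$ vanishes on the body. It satisfies $\|\tb\|\le C_*$ and $\|\tb\|_\infty^2+\|\nabla\tb\|^2\lesssim m$. In $B_1$, let $\psi_b$ be the stream function of $b$ with zero mean. Then
\[
\|\partial_t\psi_b\|_{L^2(B_1)}\lesssim\|\partial_tb\|_{H^{-1}(B_1)}\lesssim(1+\|b\|)\|\nabla b\|.
\]
It follows that
\[
\partial_t\tb+\partial_1\tb+\tb\cdot\nabla\tb-\Delta\tb+\nabla\pi=\dv G_b,\qquad\operatorname{supp}G_b\subset B_1,\qquad\|G_b\|^2\le C_*m.
\]

Let $S$ be either $-\ee$ or $U$. Then $v=u-S-\tb$ vanishes on the body and solves \eqref{veq}, with
\begin{equation}\label{G}
|G|\lesssim|v|(|S|+|\tb|)+|S||\tb|+|G_b|+|G_S|,\qquad v(0)=\alpha U-S+\cC b_0.
\end{equation}
Here $G_U=0$, while $G_{-\ee}$ is supported in $B_1$ and $\|G_{-\ee}\|^2\lesssim\|\ee\|_{H^1}^2\lesssim\epsilon$.

We now choose the weights. Set
\[
\beta=2\mu+\frac12\in\Big(1,\frac32\Big),\qquad\nu=\frac{1-2\mu}3,\qquad\sigma=\beta+2\nu,\qquad\theta=1-\frac\sigma3\in\Big(\frac12,\frac23\Big).
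\]
For a final time $T\ge2$, a radius $X\ge6$ and $0\le t\le T$, we take
\[
\tau=T-t,\qquad\gamma=\frac X{X+\tau},\qquad c=-\tau e_1,\qquad r=X\gamma^{-\theta}.
\]
Then $c'=e_1$ and $-1\le r'\le0$. Moreover,
\[
r\ge(X+\tau)^\theta,\qquad\rho_0\approx X+\tau,\qquad\phi_0\approx\gamma^\sigma.
\]
We write $\cE_X$ and $D_X$ when the dependence on $X$ matters.

Fix $\eta\le\eta_0$ so small that the first term on the right of \eqref{key} is at most $\nu Q/(2(X+\tau))$. Since $\theta>1/2$, there is $X_0$, depending only on $\cO$ and $\mu$, such that the second condition in \eqref{hyp} holds for all $X\ge X_0$. We consider only such $X$.

For these weights,
\begin{equation}\label{J}
\|U\|_\phi^2\le C_*\phi_0\rho_0^{1/2}.
\end{equation}
Indeed, where $\rho\ge\rho_0/4$ we have $\phi\lesssim r^3(\rho_0+|x|)^{-3}$, and \eqref{U2} applies. Where $\rho<\rho_0/4$ we have $x_1\le-\rho_0/2$. There, \eqref{FS2} with $2\kappa=\theta-1/2$ bounds the integral by $C_*r^2\rho_0^{2\kappa-2}\le C_*\phi_0\rho_0^{1/2}$.

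Suppose now that $\rho_0\Lambda\le\eta$ on $[0,t]$ and that, for some function $\Theta\ge0$,
\begin{equation}\label{source}
\int\phi|S|^2|v|^2+\phi_0\|G_S\|^2\lesssim\epsilon\Big(D+\frac\cE{\rho_0}\Big)+\Theta\qquad\text{on }[0,t].
\end{equation}
For small $\epsilon$, Lemma~\ref{lem:energy}, \eqref{G} and \eqref{J} give
\[
Q'+\frac D2\le\Big(\frac\nu{X+\tau}+Cm\Big)Q+C\Theta+C_*m\,\phi_0\rho_0^{1/2},\qquad Q(0)\le C_*\phi_0\rho_0^{1/2}\big|_{t=0}.
\]
The Gronwall factor between times $s$ and $t$ is at most $\Gamma(s)\gamma(s)^{-\nu}$, where $\Gamma(s)=\exp(C\int_s^\infty m)$. Also,
\[
\gamma^{-\nu}\phi_0\rho_0^{1/2}\lesssim\gamma^\beta(X+\tau)^{1/2}\le\min\big\{X(1+\tau)^{-1/2},\,X^\beta(1+\tau)^{-2\mu}\big\}.
\]
Using \eqref{conv}, we arrive at
\begin{equation}\label{master}
\cE_X(t)+\int_0^tD_X\le C_*\min\big\{XT^{-1/2},X^\beta T^{-2\mu}\big\}+C\int_0^t\Gamma\gamma^{-\nu}\Theta\dd s.
\end{equation}
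We fix $t_1\ge1$, depending on $u_0$, such that $\Gamma(t_1)\le2$.

The next lemma shows that the smallness condition in \eqref{hyp} holds for all data, once $T$ is large.

\begin{Lemma}\label{lem:small}
If $\epsilon$ is small enough, depending only on $\cO$ and $\mu$, there exists $T_*\ge2t_1$ with the following property. For $T\ge T_*$, $X\ge X_0$ and both choices of $S$, we have $\rho_0\Lambda\le\eta$ on $[0,T]$.
\end{Lemma}

\begin{proof}
Take first $S=-\ee$, and let $Z(t)=\sup_{X\ge X_0}\cE_X(t)/X$. The function $\cE_X(t)/X$ is continuous in $(X,t)$ and, by \eqref{U2}, tends to $0$ as $X\to\infty$, uniformly on $[0,T]$. So $Z$ is continuous.

At a given time, each $R\ge r$ is the radius associated with some $X'\ge X$. As $\theta>1/2$,
\[
\frac1{R^2}\int_{B(c,R)}|v|^2\lesssim\frac{X'Z}{R^2}\le\frac Z{X'+\tau}.
\]
Hence $\rho_0\Lambda\le CZ$ for all $X\ge X_0$.

The field $v$ vanishes on a disc of radius comparable to $\lambda$. Integrating along rays, we get
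\[
\int|\ee|^2|v|^2\lesssim\lambda^{2/3}|\log\lambda|\int_{B_1}|\nabla v|^2.
\]
So \eqref{source} holds with $\Theta=\epsilon\gamma^\sigma$. Since $\sigma-\nu>1$, we have $\int_0^T\gamma^{\sigma-\nu}\lesssim X$ and $\gamma^{\sigma-\nu}\le X/\tau$. We split the last integral in \eqref{master} at $t_1$ and find, for $T\ge2t_1$,
\[
Z(t)\le C\epsilon+C_*T^{-1/2}\qquad\text{as long as }CZ\le\eta\text{ on }[0,t].
\]
Also $Z(0)\le C_*T^{-1/2}$. If $\epsilon$ is small and $T$ is large, a continuity argument gives $Z\lesssim\epsilon$ on $[0,T]$. Thus $\rho_0\Lambda\lesssim\epsilon$.

Passing to $S=U$ changes $v$ by $U+\ee$, and $|U+\ee|^2\lesssim\epsilon^2/|x|$ by \eqref{U1}. For $R\ge r$,
\[
\frac1{R^2}\int_{B(c,R)}\frac{\dd x}{|x|}\lesssim\frac1{R+|c|}\le\frac1{\rho_0}.
\]
So $\rho_0\Lambda\lesssim\epsilon$ in this case too.
\end{proof}

\begin{proof}[Proof of Assertion i) of Theorem~\ref{th:main}]
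We take $S=U$ and set
\[
w=u-U-\tb,\qquad N(t)=\sup_{R\ge1}R^{-\beta}\int_{B_R}|w(t)|^2.
\]
The function $N$ is locally bounded, by \eqref{U2}. We use \eqref{U1} separately on $B_1$, on $B_{\rho_0/2}\setminus B_1$ and outside $B_{\rho_0/2}$. As $H^1(B_1)\subset L^4(B_1)$ and $\beta>1$, we get
\[
\int\phi|U|^2|w|^2\lesssim\epsilon^2\Big(D+\phi_0\rho_0^{\beta-1}N+\frac\cE{\rho_0}\Big).
\]
So \eqref{source} holds with $\Theta=\epsilon^2\gamma^\sigma(X+\tau)^{\beta-1}N$. By Lemma~\ref{lem:small} and \eqref{master}, for $T\ge T_*$,
\[
X^{-\beta}\Big(\cE_X(T)+\int_0^TD_X\Big)\le C_*T^{-2\mu}+C\epsilon^2\int_0^T\Gamma(s)\,\frac{\gamma(s)^{1+\nu}}X\,N(s)\dd s.
\]
The kernel $\gamma^{1+\nu}/X$ has integral at most $1/\nu$, and it is at most $2/T$ for $s\le T/2$. We split the integral at $t_1$ and $T/2$. With $\Phi(t)=(1+t)^{-2\mu}$, we obtain
\begin{equation}\label{cesaro}
X^{-\beta}\Big(\cE_X(T)+\int_0^TD_X\Big)\le C_*\Phi(T)+C\epsilon^2\Big(\frac1T\int_0^TN+\sup_{[T/2,T]}N\Big).
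\end{equation}
The supremum of the left-hand side over $X\ge X_0$ is at least $N(T)/C$.

We conclude as in \cite{BPP}. The profile $\Phi$ satisfies
\[
\frac1T\int_0^T\Phi\le\frac{\Phi(T)}{1-2\mu},\qquad\Phi(T/2)\le2\Phi(T).
\]
Let $N_{\max}(T)=\sup_{[0,T]}N/\Phi$, which is finite. Then \eqref{cesaro}, together with the local boundedness of $N$ on $[0,T_*]$, gives
\[
N_{\max}(T)\le C_*+C\epsilon^2N_{\max}(T).
\]
We choose $\lambda_0$ so that, in addition to the previous requirements, $C\epsilon^2\le1/2$. Then $N\le C_*\Phi$.

For $\tau\le X$ we have $\phi\gtrsim1$ on $B_X$. Returning to \eqref{cesaro}, we deduce that, for all $R\ge1$ and $t\ge T_*$,
\begin{equation}\label{local}
\int_{B_R}|w(t)|^2+\int_{(t-R)_+}^t\int_{B_R}|\nabla w|^2\le C_*R^\beta t^{-2\mu}.
\end{equation}
Since $u-U=w+\tb$ and $\|\tb(t)\|_\infty\le C_*t^{-1/2}$, Assertion i) follows.
\end{proof}

For the second assertion, we set $z=u-U=w+\tb$. We must first account for the far part of the wake, which is absent from $u$ when $\alpha=0$. Let $\cC_R$ be the operator $\cC$ rescaled to the disc $B_R$. Given $T\ge T_*$, we put
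\begin{equation}\label{W}
W(x,t)=(\alpha-1)(U-\cC_{8T}U)(x-te_1),\qquad0\le t\le T.
\end{equation}

\begin{Lemma}\label{lem:global}
For $T\ge T_*$,
\[
\|z(T)-W(T)\|^2+\int_0^T\|\nabla z\|^2\le C_*T^{1/2},\qquad\|z(T)\|_4^4\le C_*\big(1+T^{1/2}\|\nabla z(T)\|^2\big).
\]
\end{Lemma}

\begin{proof}
By \eqref{U2} and Poincar\'e's inequality, the stream function of $U$ with zero mean on $B_{8T}$ is $O(T^{1/2})$ in $L^\infty(B_{8T})$ and $O(T^{5/4})$ in $L^2(B_{8T})$. Hence
\[
\|W\|_\infty^2\le C_*T^{-1},\qquad\|\nabla W\|^2+\|W\|_4^4\le C_*T^{-1/2},\qquad\|\cC_{8T}U\|^2\le C_*T^{1/2}.
\]
Moreover, $W=0$ on $B_{3T}$ and $(\partial_t+\partial_1)W=0$. So $v=w-W$ has finite energy, with $\|v(0)\|^2\le C_*T^{1/2}$. It solves \eqref{veq}, with
\[
|G|\lesssim|v|\big(|U|+|\tb|+|W|\big)+|U||\tb|+|G_b|+|\nabla W|+|W|\big(|W|+|U|+|\tb|\big).
\]
By \eqref{U2},
\[
\int|U|^2|v|^2\le C_*\big(T^{\beta-1}N+T^{-1}\|v\|^2\big),\qquad\int|U|^2|\tb|^2\le C_*\|\tb\|\|\tb\|_\infty\le C_*\sqrt m.
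\]
The ordinary energy inequality $\frac{\rm d}{{\rm d}t}\|v\|^2+\|\nabla v\|^2\le\|G\|^2$ thus gives
\[
\frac{\rm d}{{\rm d}t}\|v\|^2+\|\nabla v\|^2\le C_*\big(T^{-1}+m\big)\|v\|^2+C_*\big(T^{\beta-1}\Phi+m+\sqrt m+T^{-1/2}\big).
\]
The integral of the last term over $[0,T]$ is at most $C_*T^{1/2}$. Since $z=v+W+\tb$, Gronwall's lemma gives the first estimate. The second follows from Ladyzhenskaya's inequality applied to $z(T)-W(T)$.
\end{proof}

\begin{proof}[Proof of Assertion ii) of Theorem~\ref{th:main}]
Let $t$ be large. In $\Omega$, the vorticity $\zeta=\curl z$ solves
\[
\partial_t\zeta+(e_1+u)\cdot\nabla\zeta-\Delta\zeta=-\dv(z\curl U).
\]
Let $Y\in[4,t/2]$ be a power of $2$. Choose a cutoff $\chi_Y$ equal to $1$ on $\{Y\le|x|\le2Y\}$, supported in $\{Y/2\le|x|\le4Y\}$, with $|\nabla\chi_Y|\lesssim1/Y$. For the largest such $Y$, we take instead $\chi_Y=1$ on all of $\{|x|\ge Y\}$. Let $\Sigma$ be the support of $\chi_Y$.

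We multiply the equation by $\chi_Y^2\zeta$ and work on the time interval $[t-Y,t]$. There, $\|z\|^2_{L^2(B_{4Y})}\le C_*Y^{1/2}$ by \eqref{local}. The inequality $\|f\|\lesssim\|\nabla f\|_1$, with $f=\chi_Y\zeta^2$, gives
\[
\int|z||\nabla\chi_Y|\chi_Y\zeta^2\le C_*Y^{-3/4}\|\zeta\|_{L^2(\Sigma)}\big(\|\chi_Y\nabla\zeta\|+Y^{-1}\|\zeta\|_{L^2(\Sigma)}\big).
\]
With \eqref{U2} and Young's inequality, we obtain
\[
\frac{\rm d}{{\rm d}s}\|\chi_Y\zeta\|^2\le\frac{C_*}Y\|\zeta\|^2_{L^2(\Sigma)}+C_*\int_{|x|\ge Y/2}\frac{|z|^2}{|x|^2}.
\]
As in \cite[Lemma 2.3]{BPP}, we multiply by $s-t+Y$ and integrate in time:
\begin{equation}\label{ens}
\|\chi_Y\zeta(t)\|^2\le\frac{C_*}Y\int_{t-Y}^t\|\zeta\|^2_{L^2(\Sigma)}\dd s+C_*Y\sup_{[t-Y,t]}\int_{|x|\ge Y/2}\frac{|z|^2}{|x|^2}.
\end{equation}

By \eqref{local} and Lemma~\ref{lem:free}, the first term is at most $C_*(Y^{\beta-1}t^{-2\mu}+t^{-1})$. For the largest $Y$ we use Lemma~\ref{lem:global} instead, which bounds it by $C_*t^{-1/2}$. For the second term, \eqref{local} and the bounds $\|\tb\|\le C_*$, $\|\tb\|_8^2\le C_*t^{-3/4}$ give, on $[t/2,t]$,
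\begin{equation}\label{tail}
\int_{|x|\ge Y/2}\frac{|z|^2}{|x|^2}\le C_*\big(Y^{\beta-2}t^{-2\mu}+\min\{Y^{-2},Y^{-1/2}t^{-3/4}\}\big).
\end{equation}
We sum \eqref{ens} over $Y$. Since $\beta>1$ and $\beta-1-2\mu=-1/2$, this yields $\int_{|x|\ge4}\zeta(t)^2\le C_*t^{-1/2}$. On $B_4$ we use \eqref{local}. As $\|\nabla z\|=\|\curl z\|$, we conclude that
\begin{equation}\label{window}
\int_{t-2}^t\|\nabla z\|^2\dd s\le C_*t^{-1/2}.
\end{equation}

It remains to turn \eqref{window} into a bound at each time. From now on, all norms are taken over $\Omega$. We have $z=0$ on $\partial\Omega$ and
\[
\partial_tz-\Delta z+\nabla p=f,\qquad f=-(e_1+U+z)\cdot\nabla z-z\cdot\nabla U.
\]
Testing with $\partial_tz$ gives $\frac{\rm d}{{\rm d}t}\|\nabla z\|^2+\|\partial_tz\|^2\le\|f\|^2$. The standard estimate for the Stokes system and Sobolev's inequality give
\begin{equation}\label{stokes}
\|\nabla^2z\|\le C_*\big(\|f\|+\|\partial_tz\|+\|\nabla z\|\big),\qquad\|z\|_\infty\le C_*\big(\|z\|_4+\|\nabla^2z\|\big).
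\end{equation}
By \eqref{U2}, \eqref{local} and \eqref{tail}, $\|z\cdot\nabla U\|\le C_*t^{-1/4}$. Therefore, whenever $\|\nabla z\|$ is below a small constant depending on $\lambda$,
\begin{equation}\label{f}
\|f\|\le\tfrac12\|\partial_tz\|+C_*(1+\|z\|_4)\|\nabla z\|+C_*t^{-1/4}.
\end{equation}
At such times, Lemma~\ref{lem:global} gives
\[
\frac{\rm d}{{\rm d}t}\|\nabla z\|^2+\frac12\|\partial_tz\|^2\le C_*\big(1+t^{1/2}\|\nabla z\|^2\big)\|\nabla z\|^2+C_*t^{-1/2}.
\]
By \eqref{window}, there is a time in $[t-2,t-1]$ at which $\|\nabla z\|^2\le C_*t^{-1/2}$. Also by \eqref{window}, the coefficient $1+t^{1/2}\|\nabla z\|^2$ has bounded integral over $[t-2,t]$. Gronwall's lemma and a continuity argument now yield
\[
\|\nabla z(t)\|^2+\int_{t-1}^t\|\partial_tz\|^2\dd s\le C_*t^{-1/2}.
\]
This is the first estimate in ii). It also shows that $\|z\|_4$ and $\|\nabla u\|$ are bounded for large $t$.

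Differentiating the equation in time and using Ladyzhenskaya's inequality, we get $\frac{\rm d}{{\rm d}t}\|\partial_tz\|^2\lesssim\|\nabla u\|^2\|\partial_tz\|^2$. Hence $\|\partial_tz(t)\|\le C_*t^{-1/4}$, and then $\|\nabla^2z(t)\|\le C_*t^{-1/4}$ by \eqref{stokes} and \eqref{f}. Finally, for $4\le q<\infty$ and with constants depending also on $q$,
\[
\|z\|_\infty\le C_*\big(\|z\|_q+\|\nabla^2z\|\big)\le C_*\big(\|z\|_4^{4/q}\|\nabla z\|^{1-4/q}+\|\nabla^2z\|\big)\le C_*t^{-1/4+1/q}.
\]
Taking $q$ large and undoing the scaling completes the proof.
\end{proof}

\appendix
\section{An illustration of Theorem~\ref{th:main}}

At time $t$, a flow of finite energy has built up the wake only to a distance of order $t$. The missing part determines the rate of convergence.

\begin{Example}\label{Ex}
Let $u$ be any finite-energy solution as in Corollary~\ref{cor}, for instance the one starting from rest. We show that
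\[
\|\nabla(u(T)-U)\|\approx T^{-1/4}\qquad\text{as }T\to+\infty,
\]
with constants depending on the solution. Only the lower bound remains to be proved.

We use the rescaled variables of Section~2, with $\alpha=0$. Let $Y=nT$, where $n\ge8$, and consider the rectangle
\[
\mathcal R=\{Y<x_1-T<2Y,\ |x_2|<\sqrt Y\}.
\]
For a function $g$ on $\mathcal R$, let $\Pi g$ be $g$ minus its average in $x_2$. By \eqref{W}, $W(x,T)=-U(x-Te_1)$ on $\mathcal R$. So \eqref{FS3} gives, for large $T$,
\[
\|\Pi W_1(T)\|_{L^2(\mathcal R)}\ge c_*Y^{1/4},
\]
where $c_*>0$ does not depend on $n$. On the other hand, $\|z(T)-W(T)\|\le C_*T^{1/4}$ by Lemma~\ref{lem:global}. We fix $n$ so large that $c_*n^{1/4}\ge2C_*$. Poincar\'e's inequality in $x_2$ then gives
\[
\frac{c_*}2\,Y^{1/4}\le\|\Pi z_1(T)\|_{L^2(\mathcal R)}\le C\sqrt Y\,\|\nabla z(T)\|,
\]
which is the required lower bound.
\end{Example}

\end{document}
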